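# On the Siegel distribution and the extensions of nilpotency class two of an imaginary quadratic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how the commutators of the absolute Galois group of an imaginary quadratic field $K$ act on roots of elliptic units. On the derivatives of the Siegel distribution this action is given by a determinant. We deduce explicit generators, with an explicit reciprocity law, for the extensions of $K$ of nilpotency class two and degree prime to $6$.

## 0. Introduction

Anderson showed in [1], building on work of Das [4], that Kubert's universal ordinary distribution [9] controls more than the abelian extensions of $\mathbb Q$. From its sign cohomology he obtained explicit square roots which generate the largest Galois extension of $\mathbb Q$ whose commutators are central and killed by $2$. He computed the action of commutators on these roots, and asked whether elliptic units give a similar formula over an imaginary quadratic field $K$. His construction, like its function field version [2], is tied to the roots of unity of the base field. So is the torsion of Yin's universal distribution of $K$ [16]: Belliard and Oukhaba [3] proved that it has no $\ell$-part unless $K$ contains the $\ell$-th roots of unity. Yet by a theorem of Tate (see [12]), $K$ has extensions of nilpotency class two with commutators of every order. The Galois groups of such extensions have been studied [6, 8], but to our knowledge they have not been generated by special values.

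In this article we extend Kronecker's Jugendtraum to these extensions. For every prime power $n\ge3$ we define monomials in the values of the Siegel function, and we prove that commutators act on their $n$-th roots through a determinant of $S$-units (Theorem 3.1). This answers Anderson's question. The reason behind the formula is that the extension class attached to the Siegel distribution is, away from $\ell$, the Haar measure. We then construct radicals which generate exactly the $\ell$-part of the maximal extension of class two of $K$, in all exponents, and we give the action of commutators on them (Theorem 4.1). This holds for every $K$ and every $\ell\geq5$, and for $\ell=3$ unless the discriminant is $\equiv6 \bmod 9$. We do not prove generation at the remaining primes. We end with examples.

Several tools are borrowed. Derivatives of units and their descent are due to Kolyvagin [7], and Ouyang [11] related them to the cohomology of the universal distribution. The cocycles used here to define them are those of Spiess [14, 5]. The uniqueness argument for Haar measure is Weil's [15].

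## 1. General formalism

Throughout, $K\subset\mathbb C$ is an imaginary quadratic field of discriminant $d_K$, $\ell$ is a prime number, and $n$ is a power of $\ell$. We use the following notation.

- $\mathcal O$ := the ring of integers of $K$; $K_\ell:=K\otimes\mathbb Q_\ell$ and $\mathcal O_\ell:=\mathcal O\otimes\mathbb Z_\ell$.
- $\langle a,b\rangle:=(a\bar b-\bar ab)/\sqrt{d_K}$, where $\operatorname{Im}\sqrt{d_K}>0$. This alternating form is unimodular on $\mathcal O$.
- $\mathbb A$ := the ring of finite adeles of $K$, and $J:=\mathbb A^\times$.
- $\mathcal G:=\mathrm{Gal}(\overline K/K)$, $\mathcal G':=\mathrm{Gal}(\overline K/K^{ab})$ and $G:=\mathcal G/\mathcal G'$.
- $\omega:G\to\mathbb Z_\ell^\times$ := the cyclotomic character, and $\zeta_m:=e^{2\pi i/m}$.
- $\mathcal P_n$ := the set of primes $\mathfrak q$ of $K$ with $N\mathfrak q\equiv1\bmod n$.
- $K^{(2)}$ := the maximal Galois extension of $K$ of nilpotency class at most two.
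- $K^{(2)}_\ell$ := the maximal pro-$\ell$ subextension of $K^{(2)}/K^{ab}$.

For a finite set $S$ of primes not dividing $\ell$ we put:

- $K_S:=\prod_{\mathfrak q\in S}K_{\mathfrak q}$ and $\mathcal O_S:=\prod_{\mathfrak q\in S}\mathcal O_{\mathfrak q}$.
- $W_S$ := the product of the $\mathcal O_{\mathfrak q}^\times$ over the primes $\mathfrak q\nmid\ell$ outside $S$.

We normalize the reciprocity map $s\mapsto\sigma_s$ so that uniformizers go to inverse Frobenius elements. It identifies $J/K^\times$ with $G$, and we often write $s$ for $\sigma_s$. Then $\omega(s)=N(s_\ell)\prod_{\mathfrak q}|s_{\mathfrak q}|_{\mathfrak q}$.

For a closed subgroup $H$ of $G$, let $\mathrm{Alt}(H)$ be the group of continuous alternating forms $H\times H\to\mathbb Q_\ell/\mathbb Z_\ell$. A form $B$ with values in $\mathbb Z/n$ gives an element $\frac1nB$ of $\mathrm{Alt}(H)$. For two characters we put $(e\wedge e')(s,t):=e(s)e'(t)-e(t)e'(s)$.

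For $\rho\in\mathcal G'$ and $x\in K^{ab\times}$, the Kummer symbol $(\rho,x)\in\mathbb Z_\ell$ is defined by $\rho(x^{1/m})=\zeta_m^{(\rho,x)}x^{1/m}$ for all powers $m$ of $\ell$. It is bilinear, it vanishes when $x$ is a root of unity, and
$$(\sigma\rho\sigma^{-1},\sigma x)=\omega(\sigma)\,(\rho,x)\qquad(\sigma\in\mathcal G).\tag{1}$$

We say that $x$ is *$n$-central for $H$* if $\sigma x\equiv x^{\omega(\sigma)}$ modulo $(K^{ab\times})^n$ for all $\sigma\in H$. By (1), the character $\rho\mapsto(\rho,x)\bmod n$ is then invariant under conjugation by the inverse image of $H$ in $\mathcal G$. It therefore defines a central extension of $H$, whose commutator pairing is the alternating form
$$B_x(\sigma,\tau):=([\tilde\sigma,\tilde\tau],x)\in\mathbb Z/n.$$
Here tildes denote lifts to $\mathcal G$, and $[\tilde\sigma,\tilde\tau]=\tilde\sigma\tilde\tau\tilde\sigma^{-1}\tilde\tau^{-1}$.

**Lemma 1.1.** *If $x$ is $n$-central for $G$, then $x^{1/n}\in K_\ell^{(2)}$. A family of such radicals generates $K^{(2)}_\ell$ over $K^{ab}$ as soon as the forms $\frac1nB_x$ generate $\mathrm{Alt}(G)$.*

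**Proof.** The characters of $\mathrm{Gal}(K_\ell^{(2)}/K^{ab})$ are the conjugation invariant characters of $\mathcal G'$ of $\ell$-power order. Such a character is determined by its values on commutators. So this character group embeds in $\mathrm{Alt}(G)$, and both assertions follow. ∎

## 2. The Siegel distribution and its derivatives

Let $L=\mathbb Zw_1+\mathbb Zw_2$ be a lattice with $\tau=w_1/w_2$ in the upper half plane. Let $z=a_1w_1+a_2w_2\notin L$ with $a_1,a_2\in\mathbb Q$. With $q=e^{2\pi i\tau}$ and $q_z=e^{2\pi iz/w_2}$, the Siegel function is
$$g(z,L)=-q^{(a_1^2-a_1+1/6)/2}\,e^{\pi ia_2(a_1-1)}(1-q_z)\prod_{k\ge1}(1-q^kq_z)(1-q^k/q_z).$$
We use the following classical facts ([10], Ch. 2, §§1 and 4, and Ch. 11, §1).

**(S1)** The number $\theta(z,L):=g(z,L)^{12}$ is independent of the basis and invariant under homothety. Translating $z$ by an element of $L$ multiplies it by a root of unity. In particular $\theta(z+b,\mathcal O)=e^{12\pi i\langle z,b\rangle}\theta(z,\mathcal O)$ for $b\in\mathcal O$.

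**(S2)** For a sublattice $L'\subset L$ we have $g(z,L)=\prod_{z'\in(z+L)/L'}g(z',L')$ up to a root of unity.

**(S3)** Let $\mathfrak a$ be a fractional ideal and $N\geq 1$ an integer with $Nz\in\mathfrak a$. Then $g(z,\mathfrak a)\in K^{ab}$. If $s\in J$, and $z'\in K$ is congruent to $sz$ modulo $Ns\hat{\mathfrak a}$, then $\sigma_s\theta(z,\mathfrak a)=\theta(z',s\mathfrak a)$.

Fact (S3) is Shimura's reciprocity law ([13], Theorem 6.31). It applies because $g$ is a modular function with cyclotomic coefficients, and $\mathrm{GL}_2(\mathbb Z/N^2)$ acts on the functions $\theta$ through their indices $(a_1,a_2)\in N^{-1}\mathbb Z^2/N\mathbb Z^2$.

Let $\phi:\mathbb A\to\mathbb Z$ be locally constant with compact support, and suppose $\phi(0)=0$. Choose a fractional ideal $\mathfrak a$ such that $\phi$ is $\hat{\mathfrak a}$-periodic, and put
$$u(\phi):=\prod_{z\in K/\mathfrak a}g(z,\mathfrak a)^{\phi(z)}\in K^{ab\times}/\{\text{roots of unity}\}.$$
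By (S2) this does not depend on $\mathfrak a$, and by (S3)
$$u(s\phi)=\sigma_su(\phi),\qquad\text{where }(s\phi)(y):=\phi(s^{-1}y).\tag{2}$$
We call $u$ the *Siegel distribution*.

Let now $n\ge3$ and $S=\{\mathfrak q_1,\dots,\mathfrak q_r\}\subset\mathcal P_n$. Put
$$U:=1+n\mathcal O_\ell,\qquad P:=U\times K_S^\times\times W_S\subset J,\qquad E:=K^\times\cap P,\qquad H_S:=P/E.$$
The group $H_S$ is open in $G$, and $\omega\equiv1\bmod n$ on it. The map $\lambda(s):=n^{-1}\log s_\ell$ is an isomorphism from $U$ to $\mathcal O_\ell$. In particular $E$ has no torsion, so it is free of rank $r$. We fix a basis $\varepsilon_1,\dots,\varepsilon_r$ of $E$.

Write $\mathcal C(X)$ for the group of locally constant functions $X\to\mathbb Z$ with compact support, and put
$$\mathcal S:=\mathcal C(U)\otimes\mathcal C(K_S)=\mathcal C(U)\otimes\bigotimes_i\mathcal C(K_{\mathfrak q_i}).$$
We regard elements of $\mathcal S$ as functions on $\mathbb A$, by taking the characteristic function of $\mathcal O_{\mathfrak q}$ at every other prime $\mathfrak q$. By (2), $u$ factors through the coinvariants $\mathcal S_E$. These play the role of the level groups of [3].

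Choose homomorphisms $\chi_i:K_{\mathfrak q_i}^\times\to\mathbb Z/n$. Let $f_i$ be the function on $K_{\mathfrak q_i}^\times$ which equals $\chi_i$ on the nonzero integers and $0$ elsewhere. For $s\in P$, the function
$$z_i(s):=sf_i-f_i$$
has the constant value $-\chi_i(s)$ near $0$. So $z_i$ is a $1$-cocycle of $P$ with values in $\mathcal C(K_{\mathfrak q_i})/n$. All cohomology below is that of abstract groups. We obtain a class
$$\mathbf z:=1_U\cup z_1\cup\dots\cup z_r\in H^r(P,\mathcal S/n).$$

**Definition 2.1.** The *derivative* attached to $(n,S,\chi)$ is $x:=u(\phi)\in K^{ab\times}/(K^{ab\times})^n$, where
$$\phi:=\sum_{\pi\in\mathfrak S_r}\mathrm{sgn}(\pi)\;1_U\otimes\bigotimes_{i=1}^r\ \varepsilon_{\pi(1)}\cdots\varepsilon_{\pi(i-1)}\,z_i(\varepsilon_{\pi(i)})\ \in\mathcal S/n.$$

Thus $x$ is an explicit monomial in Siegel values. It is a unit outside $\ell$ ([10], Ch. 2, §2).

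**Proposition 2.2.** *The class of $\phi$ in $(\mathcal S/n)_E$ is fixed by $P$. Hence $x$ is $n$-central for $H_S$.*

**Proof.** For any $E$-module $M$, Poincaré duality identifies $H^r(E,M)$ with $M_E$. The identification evaluates a cocycle on $\sum\mathrm{sgn}(\pi)[\varepsilon_{\pi(1)}|\cdots|\varepsilon_{\pi(r)}]$. So $\phi$ corresponds to the restriction of $\mathbf z$ to $E$. Since $P$ is abelian, the identification is $P$-equivariant, and a class restricted from $P$ is $P$-invariant. The second assertion follows from (2). ∎

## 3. On the action of commutators

Let $\lambda_1,\lambda_2$ be the coordinates of $\lambda$ in a basis of $\mathcal O$ on which $\langle\ ,\ \rangle$ takes the value $1$. Put $\chi_i^*(s):=\chi_i(s)+v_{\mathfrak q_i}(s)\chi_i(-1)$, so that $\chi_i^*=\chi_i$ when $\ell$ is odd. Define
$$\Phi:=(\lambda_1,\lambda_2,\chi_1^*,\dots,\chi_r^*):P\longrightarrow(\mathbb Z/n)^{r+2}.$$

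**Theorem 3.1.** *Let $x$ be the derivative attached to $(n,S,\chi)$. For all $s,t\in P$ we have*
$$B_x(s,t)=\pm\det\big(\Phi(s),\Phi(t),\Phi(\varepsilon_1),\dots,\Phi(\varepsilon_r)\big),$$
*where the sign depends only on $r$.*

**Proof.** Put $\mathcal D:=\mathrm{Hom}(\mathcal S,\mathbb Z_\ell)$, with the action $(s\mu)(\psi):=\omega(s)\mu(s^{-1}\psi)$ of $P$. Evaluation gives a $P$-invariant pairing $\mathcal D\times\mathcal S/n\to\mathbb Z/n$. Define
$$\Omega:\mathcal G'\longrightarrow\mathcal D^E,\qquad\Omega(\rho)(\psi):=(\rho,u(\psi)).$$
By (1) and (2), $\Omega(\tilde\sigma_s\rho\tilde\sigma_s^{-1})=s\,\Omega(\rho)$ for $s\in P$. The inverse image of $H_S$ in $\mathcal G$ is an extension of $H_S$ by $\mathcal G'$. Pushing it out along $\Omega$ gives a class in $H^2(H_S,\mathcal D^E)$. Let $\mathbf c\in H^2(P,\mathcal D)$ be its inflation.

Fix $s,t\in P$. Map $\Pi:=\mathbb Z^2\times E$ to $P$ by sending the basis of $\mathbb Z^2$ to $s,t$.

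**Lemma 3.2.** *The value of $\mathbf c\cup\mathbf z\in H^{r+2}(P,\mathbb Z/n)$ on the fundamental class of $\Pi$ is $\pm B_x(s,t)$, with a sign depending only on $r$.*

**Proof.** On $\Pi$, the class $\mathbf c$ is inflated from a class $\mathbf c'\in H^2(\mathbb Z^2,\mathcal D^E)$. The Hochschild–Serre spectral sequence gives
$$H^{r+2}(\Pi,\mathbb Z/n)=H^2(\mathbb Z^2,H^r(E,\mathbb Z/n))=H^2(\mathbb Z^2,\mathbb Z/n).$$
It is multiplicative, so $\mathbf c\cup\mathbf z$ corresponds, up to sign, to the product of $\mathbf c'$ with the restriction of $\mathbf z$ to $E$. That restriction is $\phi\in(\mathcal S/n)_E$. The product is therefore the image of $\mathbf c'$ under evaluation at $\phi$. This is the pull-back to $\mathbb Z^2$ of the central extension defined by $x$. Its value on the fundamental class is the commutator of lifts of the two generators. ∎

We now determine $\mathbf c$. Let $\mathcal D_0:=\mathrm{Hom}(\mathcal C(U),\mathbb Z_\ell)$, with the action of $U$ given by the same formula. Let $P$ act on it through $U$. We have $\mathcal D=\mathrm{Hom}(\mathcal C(K_S),\mathcal D_0)$. Restriction to $U$, followed by evaluation at $1_{\mathcal O_S}$, defines a map
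$$\mathrm{ev}:H^2(P,\mathcal D)\longrightarrow H^2(U,\mathcal D_0).$$
Put $\mathbf c_0:=\mathrm{ev}(\mathbf c)$. Let $h=\bigotimes h_i$ be the additive Haar measure on $K_S$, with $h_i(\mathcal O_{\mathfrak q_i})=1$. It takes values in $\mathbb Z_\ell$. Since $\omega(s)=|s|$ on $K_S^\times$, the map $\mu\mapsto\mu\otimes h$ from $\mathcal D_0$ to $\mathcal D$ is $P$-equivariant.

**Proposition 3.3.** *We have $\mathbf c=\mathrm{inf}(\mathbf c_0)\otimes h$.*

**Proof.** Both sides have image $\mathbf c_0$ under $\mathrm{ev}$, so it suffices to prove that $\mathrm{ev}$ is injective.

Let $\gamma_1,\gamma_2\in U$ be the basis dual to $\lambda_1,\lambda_2$. Let $\Gamma\simeq\mathbb Z^2$ be the abstract group they generate. Multiplying measures by the function $\omega^{-1}$ identifies $\mathcal D_0$ with $\mathbb Z_\ell[[U]]=\mathbb Z_\ell[[\gamma_1-1,\gamma_2-1]]$. The Koszul complex gives $H^0(\Gamma,\mathcal D_0)=H^1(\Gamma,\mathcal D_0)=0$ and $H^2(\Gamma,\mathcal D_0)\simeq\mathbb Z_\ell$. Since $\mathcal C(K_S)$ is a free abelian group, we get
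$$H^0(\Gamma,\mathcal D)=H^1(\Gamma,\mathcal D)=0,\qquad H^2(\Gamma,\mathcal D)\simeq\mathrm{Hom}(\mathcal C(K_S),\mathbb Z_\ell).$$
Restriction to $\Gamma$ therefore embeds $H^2(P,\mathcal D)$ in the group of linear forms $\mu$ on $\mathcal C(K_S)$ such that $\mu(s\psi)=|s|\mu(\psi)$ for $s\in K_S^\times$. For a class in the kernel of $\mathrm{ev}$ we have $\mu(1_{\mathcal O_S})=0$.

We claim that such a $\mu$ is zero. Suppose first that $S=\{\mathfrak q\}$, and let $\pi$ be a uniformizer. Then $\mu$ vanishes on every $\pi^j\mathcal O_{\mathfrak q}$, hence on every $\pi^j\mathcal O_{\mathfrak q}^\times$. The cosets of $1+\pi^k\mathcal O_{\mathfrak q}$ in $\pi^j\mathcal O_{\mathfrak q}^\times$ all have the same measure. As $\mathbb Z_\ell$ has no torsion, that measure is $0$. Thus $\mu=0$. In general, apply this argument to one variable at a time. ∎

It remains to treat the case $S=\emptyset$.

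**Proposition 3.4.** *For $x_0=g(1/n,\mathcal O)$, the restriction of $B_{x_0}$ to $U$ is $\lambda_1\wedge\lambda_2$.*

**Proof.** Let $m=nN$ with $N$ a power of $\ell$. Let $s=1+ma$ and $t=1+mb$ with $a,b\in\mathcal O_\ell$. Put $\theta:=\theta(1/m,\mathcal O)$. By (S1) and (S3),
$$\sigma_s\theta=\zeta_m^{6\langle1,a\rangle}\theta,\qquad\sigma_t\theta=\zeta_m^{6\langle1,b\rangle}\theta.$$
Let $y^m=\theta$. Then $\tilde\sigma_sy=\zeta_{m^2}^\alpha y$ and $\tilde\sigma_ty=\zeta_{m^2}^\beta y$, where $\alpha\equiv6\langle1,a\rangle$ and $\beta\equiv6\langle1,b\rangle$ modulo $m$. Also $\omega(s)\equiv1+m\operatorname{Tr}a$ and $\omega(t)\equiv1+m\operatorname{Tr}b$ modulo $m^2$. Comparing $\tilde\sigma_s\tilde\sigma_ty$ with $\tilde\sigma_t\tilde\sigma_sy$ gives
$$([\tilde\sigma_s,\tilde\sigma_t],\theta)\equiv\beta\operatorname{Tr}a-\alpha\operatorname{Tr}b\equiv12\langle a,b\rangle\pmod m.\tag{3}$$

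To remove the factor $12$ we let $m$ grow. Take $S=\emptyset$, and put $\mu:=\Omega([\tilde\gamma_1,\tilde\gamma_2])\in\mathcal D_0$ and $I:=\int_U\omega^{-1}d\mu$. The usual commutator identities give
$$\Omega([\tilde\gamma_1^N,\tilde\gamma_2^N])=\sum_{0\le i,j<N}\gamma_1^i\gamma_2^j\,\mu.$$
Evaluate this on the characteristic function of $1+m\mathcal O_\ell$, whose image under $u$ is $g(1/m,\mathcal O)$. The right side becomes a Riemann sum for $I$, so
$$([\tilde\gamma_1^N,\tilde\gamma_2^N],\,g(1/m,\mathcal O))\equiv I\pmod m.\tag{4}$$
As $N$ grows, $(\gamma_i^N-1)/m$ tends to $\lambda(\gamma_i)$. So (3) and (4) give $12I=12$, that is, $I=1$. Now (4) with $N=1$ says that $B_{x_0}(\gamma_1,\gamma_2)=1$. ∎

We can now finish the proof of the theorem. By Proposition 3.3,
$$\mathbf c\cup\mathbf z=\mathrm{inf}(\mathbf c_0(1_U))\cup h_1(z_1)\cup\dots\cup h_r(z_r)\quad\text{in }H^{r+2}(P,\mathbb Z/n).$$
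Each $h_i(z_i)$ is a homomorphism $K_{\mathfrak q_i}^\times\to\mathbb Z/n$. Write $\mathfrak q=\mathfrak q_i$. For a unit $\eta$ and a uniformizer $\pi$ we have
$$z_i(\eta)=-\chi_i(\eta)1_{\mathcal O_{\mathfrak q}},\qquad z_i(\pi)=-\chi_i(\pi)1_{\pi\mathcal O_{\mathfrak q}}-\chi_i1_{\mathcal O_{\mathfrak q}^\times}.$$
The character $\chi_i$ is trivial on the principal units, and its sum over $(\mathcal O/\mathfrak q)^\times$ is $\chi_i(-1)$ by Wilson's theorem. Since $N\mathfrak q\equiv1\bmod n$, we obtain $h_i(z_i)=-\chi_i^*$.

The class $\mathbf c_0(1_U)$ is the central extension of $U$ defined by $x_0$. The ring $H^*(\Pi,\mathbb Z/n)$ is the algebra of alternating forms on $\Pi$, and a class of degree two corresponds to its commutator pairing. By Proposition 3.4, $\mathbf c\cup\mathbf z$ pulls back to $\pm\lambda_1\wedge\lambda_2\wedge\chi_1^*\wedge\dots\wedge\chi_r^*$. The theorem now follows from Lemma 3.2. ∎

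## 4. The maximal extension of class two

From now on we assume:

**(H)** *$K_\ell$ contains no root of unity of order $\ell$.*

This holds exactly when $\ell\ge5$, or when $\ell=3$ and $d_K\not\equiv6\bmod9$.

### 4.1. Statement of the results

Put $F_n:=K(\zeta_n)$, $d:=[F_n:K]$, $H_n:=\mathrm{Gal}(K^{ab}/F_n)$ and $G_0:=\ker\omega$. We call a finite set $S\subset\mathcal P_n$ *ample* if $H_S=H_n$. This means that the Frobenius elements of its primes generate the Galois group of the ray class field modulo $n$ over $F_n$. By Chebotarev's theorem, every finite subset of $\mathcal P_n$ lies in an ample one.

The group $\omega(G)$ is procyclic and contains $1+\ell\mathbb Z_\ell$. Let $\gamma\in G$ be an element whose image generates it. Choose an integer $a\equiv\omega(\gamma)\bmod n^2$, and put
$$c:=\frac{a^d-1}n,\qquad\nu:=\sum_{i=0}^{d-1}a^{d-1-i}\gamma^i.$$
Then $c$ is an integer prime to $\ell$, and $(\gamma-a)\nu=\gamma^d-a^d$.

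Let $x\in K^{ab\times}$ represent the derivative attached to $(n,S,\chi)$, with $S$ ample. For $\sigma\in H_n$ choose $y_\sigma$ with $y_\sigma^n=x^{\sigma-1}$. By Proposition 2.2, $y_\sigma$ is a monomial in Siegel values times a root of unity. Since $\gamma-a$ kills the $n$-th roots of unity, $y_\sigma^{\gamma-a}$ depends only on $\sigma(x)$. Form the Lagrange resolvent
$$b:=\sum_{\sigma\in\mathrm{Gal}(F_n(x)/F_n)}y_\sigma^{a-\gamma}\,\sigma(x)^j,$$
where $j\ge0$ is the least integer for which the sum is nonzero. Such a $j$ exists by Vandermonde's determinant. Finally put
$$\xi=\xi(n,S,\chi,\gamma):=y_{\gamma^d}\;b^{-\nu}\in K^{ab\times}.$$
This is a rational expression in Siegel values and roots of unity.

**Theorem 4.1.** *(i) The number $\xi$ is $n$-central for $G$. The form $B_\xi$ is determined by $B_\xi(\gamma,\cdot)=0$ together with*
$$B_\xi(s,t)=\pm\,c\,\det\big(\Phi(s),\Phi(t),\Phi(\varepsilon_1),\dots,\Phi(\varepsilon_r)\big)$$
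*for $s,t\in P$ with $\omega(s)=\omega(t)=1$.*

*(ii) As $n$, the ample set $S$, $\chi$ and $\gamma$ vary, we have*
$$K^{(2)}_\ell=K^{ab}\Big(\sqrt[n]{\xi(n,S,\chi,\gamma)}\Big).$$

**Corollary 4.2.** *Every Galois extension of $K$ of degree prime to $6$ and nilpotency class at most two lies in the field generated over $K^{ab}$ by the radicals $\sqrt[n]{\xi}$, for $\ell\geq5$. Every Galois extension of $\mathbb Q$ of odd degree and class at most two lies in the field obtained in this way from $K=\mathbb Q(i)$ and all odd $\ell$.*

**Proof of the corollary.** The compositum of such an extension with $K^{ab}$ lies in $K^{(2)}$. Its degree over $K^{ab}$ is divisible only by primes which satisfy (H). ∎

### 4.2. Proof of Theorem 4.1

We begin with (i). The map $\sigma\mapsto y_\sigma^{\gamma-a}$ is a cocycle of $H_n$. As in Hilbert's Theorem 90, it follows that
$$b^{\sigma-1}=y_\sigma^{\gamma-a}\qquad(\sigma\in H_n).\tag{5}$$
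Hence $\beta:=x^{\gamma-a}b^{-n}$ lies in $F_n^\times$. The definition of $\xi$, and (5) for $\sigma=\gamma^d$, give
$$\xi^n=x^{cn}\beta^\nu,\qquad\xi^{\gamma-a}=b^{cn}.\tag{6}$$
By the first equality, for $\sigma\in H_n$ the number $\xi^{\sigma-1}$ is $y_\sigma^{cn}$ times an $n$-th root of unity. So it is an $n$-th power in $K^{ab}$. Together with the second equality, this shows that $\xi$ is $n$-central for $G$.

The field $K^{ab}(\beta^{\nu/n^2})$ is abelian over the fixed field of $G_0$. So the first equality in (6) also gives $B_\xi=cB_x$ on $G_0$, and Theorem 3.1 gives the determinant.

Let $\sigma\in G_0$ and $\Xi^n=\xi$. Then $\tilde\sigma\Xi=\zeta y_\sigma^c\Xi$ and $\tilde\gamma\Xi=\zeta'b^c\Xi^a$, where $\zeta,\zeta'$ are $n^2$-th roots of unity. Thus
$$\tilde\gamma\tilde\sigma\,\Xi=\zeta^a\zeta'\,y_\sigma^{c\gamma}\,b^c\,\Xi^a,\qquad\tilde\sigma\tilde\gamma\,\Xi=\zeta^a\zeta'\,y_\sigma^{ca}\,b^{c\sigma}\,\Xi^a.$$
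These are equal by (5), so $B_\xi(\gamma,\sigma)=0$. Since $\gamma$ and $G_0$ generate $G$ topologically, (i) is proved.

For (ii) we must show that the determinants give enough forms. We start with two lemmas on the choice of primes.

**Lemma 4.3.** *Let $L\supset F_n$ be a finite abelian extension of $K$, and let $\sigma\in\mathrm{Gal}(L/F_n)$. Let $w\in K^\times$ not be an $n$-th power. Then infinitely many $\mathfrak q\in\mathcal P_n$ have Frobenius $\sigma$ in $L$ and satisfy $w\notin(K_{\mathfrak q}^\times)^n$.*

**Proof.** An element of $K^\times$ which is not an $\ell$-th power does not become one in $K^{ab}$. Otherwise its root would generate a Galois extension of degree $\ell$. That extension would contain $\zeta_\ell$, which would force $\zeta_\ell\in K$. As $K^{ab}$ contains all roots of unity, induction shows that $w$ is not an $n$-th power in $K^{ab}$. So some extension of $\sigma$ to $L(w^{1/n})$ moves $w^{1/n}$. Apply Chebotarev's theorem. ∎

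**Lemma 4.4.** *Let $\Sigma$ be a finite set of primes not dividing $\ell$, and let $L/K$ be finite abelian. Every character $K_\Sigma^\times\to\mathbb Z/n$ comes from a character $G\to\mathbb Z/n$ which, outside $\ell$ and $\Sigma$, ramifies only at primes that split completely in $L$.*

**Proof.** The classes in $K^\times/(K^\times)^n$ whose valuations outside $\Sigma$ are divisible by $n$ form a finite group. By Lemma 4.3, there is a finite set $T$ of primes such that each nontrivial class of this group is nontrivial at some prime of $T$. We may take these primes outside $\ell$ and $\Sigma$, and completely split in $LF_n$. Then the map
$$K_\Sigma^\times/(K_\Sigma^\times)^n\longrightarrow J/K^\times J^nW_{\Sigma\cup T}$$
is injective. Indeed, suppose that $s\in K_\Sigma^\times$ lies in $wJ^nW_{\Sigma\cup T}$ with $w\in K^\times$. Then $w$ belongs to our finite group and is trivial at $T$. So $w$ is an $n$-th power, and so is $s$. The lemma follows because $\mathbb Z/n$ is self-injective. ∎

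Let $Y_n$ be the group of continuous characters $H_n\to\mathbb Z/n$ which are unramified outside $\ell$ and $\mathcal P_n$. Here "unramified at $\mathfrak q$" means trivial on $\mathcal O_{\mathfrak q}^\times$. For $\mathfrak q\in\mathcal P_n$, the whole group $K_{\mathfrak q}^\times$ maps into $H_n$. We fix a uniformizer $\pi_{\mathfrak q}$ and a unit $\eta_{\mathfrak q}$ which generates $(\mathcal O/\mathfrak q)^\times$. They form a basis of $K_{\mathfrak q}^\times/(K_{\mathfrak q}^\times)^n$ over $\mathbb Z/n$. For an alternating form $B$ on $H_n$ we put $\mathrm{inv}_{\mathfrak q}B:=B(\eta_{\mathfrak q},\pi_{\mathfrak q})$.

**Lemma 4.5.** *Let $\Sigma\subset\mathcal P_n$ and $Y\subset Y_n$ be finite sets. The restriction map $Y_n\to\mathrm{Hom}(K_\Sigma^\times,\mathbb Z/n)$ has a linear section $j$ with the following property at each $\mathfrak q\in\mathcal P_n\setminus\Sigma$. If one of the two sets $Y$ and $\operatorname{Im}j$ contains a character ramified at $\mathfrak q$, then all the characters in the other set vanish on $K_{\mathfrak q}^\times$.*

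**Proof.** Apply Lemma 4.4 to each element of a basis of the free $\mathbb Z/n$-module $\mathrm{Hom}(K_\Sigma^\times,\mathbb Z/n)$. Prescribe in addition the zero character at the primes of $\mathcal P_n\setminus\Sigma$ where $Y$ ramifies. Take for $L$ the extension of $F_n$ cut out by $Y$. ∎

We call $(e,e')\in Y_n^2$ a *Scholz pair* if the image of $K_{\mathfrak q}^\times$ in $(\mathbb Z/n)^2$ is cyclic for every $\mathfrak q\in\mathcal P_n$. This is the local condition of the Scholz–Reichardt method. It holds at $\mathfrak q$ if both characters are unramified there, or if one of them vanishes on $K_{\mathfrak q}^\times$. The next proof adds primes one at a time, as is usual in the theory of Euler systems.

**Proposition 4.6.** *Let $(e,e')$ be a Scholz pair which maps $H_n$ onto $(\mathbb Z/n)^2$. Then there is a derivative $x$, with $S$ ample, such that $B_x$ is a unit multiple of $e\wedge e'$.*

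**Proof.** Choose an ample $S$ which contains the primes of $\mathcal P_n$ where $e$ or $e'$ ramifies. For $\mathfrak q\in S$, the restrictions of $e$ and $e'$ generate a cyclic subgroup of $\mathrm{Hom}(K_{\mathfrak q}^\times,\mathbb Z/n)\simeq(\mathbb Z/n)^2$. So they are multiples of one surjective character $\chi_{\mathfrak q}$. With this choice of $\chi$, the map $\Phi$ is onto, and $(e,e')$ factors through the quotient
$$Q:=(\mathbb Z/n)^{r+2}/\Phi(E)$$
of $H_n$. We have $\dim Q/\ell Q=2+\delta$, where $\delta$ is the dimension of the kernel of $\Phi:E/E^\ell\to\mathbb F_\ell^{r+2}$.

If $\delta=0$, the $\Phi(\varepsilon_i)$ are part of a basis. Then $Q$ is free of rank two, and $(e,e')$ is an isomorphism on it. Theorem 3.1 gives the result.

Suppose $\delta>0$. We show that adding one prime lowers $\delta$. Take $\varepsilon\in E\setminus E^\ell$ with $\Phi(\varepsilon)\equiv0\bmod\ell$. Then $\varepsilon$ is not an $\ell$-th power in $K$. Indeed, $\varepsilon$ has an $\ell$-th root in $U$, and by (H) this is its only one in $K_\ell$. So a root in $K$ would lie in $E$. Since $\zeta_\ell\notin K$, it follows that $\varepsilon^{n/\ell}$ is not an $n$-th power in $K$.

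The kernel of $(e,e')$ is a nonzero direct summand of $Q$, so it contains an element $\sigma\notin\ell Q$. By Lemma 4.3 there is $\mathfrak q\in\mathcal P_n\setminus S$ such that $\pi_{\mathfrak q}$ maps to $\sigma$ and $\varepsilon$ is not an $\ell$-th power in $K_{\mathfrak q}$. Add $\mathfrak q$ to $S$, with $\chi_{\mathfrak q}(\eta_{\mathfrak q})=1$ and $\chi_{\mathfrak q}(\pi_{\mathfrak q})=0$. Both $e$ and $e'$ vanish on $K_{\mathfrak q}^\times$, so they factor through the new quotient $Q'$.

A character $\psi:Q'\to\mathbb F_\ell$ is a linear combination of $\chi_{\mathfrak q}$ and the old coordinates of $\Phi$. We have $\psi(\varepsilon)=0$ and $\chi_{\mathfrak q}(\varepsilon)\not\equiv0\bmod\ell$, so $\chi_{\mathfrak q}$ does not occur in it. Hence $\psi$ factors through $Q$ and kills $\sigma$. Therefore $\dim Q'/\ell Q'<\dim Q/\ell Q$. ∎

Let $\mathcal A_n$ be the group of forms on $H_n$ generated by the $e\wedge e'$ with $e,e'\in Y_n$. Let $\mathcal R_n$ be the group generated by the forms $B_x$ with $S$ ample.

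**Proposition 4.7.** *If $B\in\mathcal A_n$ and $\mathrm{inv}_{\mathfrak q}B=0$ for all $\mathfrak q\in\mathcal P_n$, then $B\in\mathcal R_n$.*

**Proof.** We first show that $e\wedge e'\in\mathcal R_n$ for every Scholz pair. Choose two primes $\mathfrak p,\mathfrak p'\in\mathcal P_n$ at which $e$ and $e'$ vanish. Apply Lemma 4.5 with $\Sigma=\{\mathfrak p,\mathfrak p'\}$ and $Y=\{e,e'\}$ to extend the valuation $v_{\mathfrak p}$ to a character $\alpha$. Apply it again with $Y=\{e,e',\alpha\}$ to extend $v_{\mathfrak p'}$ to a character $\alpha'$. The four pairs $(\alpha+ie,\alpha'+i'e')$, with $i,i'\in\{0,1\}$, are Scholz pairs. They are onto, as their values at $\pi_{\mathfrak p}$ and $\pi_{\mathfrak p'}$ show. The alternating sum of their exterior products is $e\wedge e'$. So the claim follows from Proposition 4.6.

Now write $B=\sum_ke_k\wedge e_k'$. Let $Y$ be the set of all the $e_k$ and $e'_k$, and let $\Sigma\subset\mathcal P_n$ be the set of primes where they ramify. Let $j$ be a section given by Lemma 4.5 for $Y$, and let $j'$ be one for $Y\cup\operatorname{Im}j$. Denote restriction to $K_\Sigma^\times$ by a bar. For $e,e'\in Y$, both $(e,\ e'-j\bar e')$ and $(e-j'\bar e,\ j\bar e')$ are Scholz pairs. Hence
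$$B\equiv\sum_k\{\bar e_k,\bar e'_k\}\pmod{\mathcal R_n},\qquad\text{where }\{\psi,\psi'\}:=j'\psi\wedge j\psi'.$$

The pair $(j'\psi,j\psi')$ always satisfies the Scholz condition outside $\Sigma$. So $\{\psi,\psi'\}\in\mathcal R_n$ when $\psi=\psi'$, and also when $\psi$ and $\psi'$ are supported at different primes of $\Sigma$. Modulo $\mathcal R_n$, the bilinear symbol $\{\ ,\ \}$ therefore factors through
$$\bigoplus_{\mathfrak q\in\Sigma}\textstyle\bigwedge^2\mathrm{Hom}(K_{\mathfrak q}^\times,\mathbb Z/n)\simeq(\mathbb Z/n)^\Sigma.$$
The image of $\sum_k\bar e_k\otimes\bar e_k'$ in this group is $(\mathrm{inv}_{\mathfrak q}B)_{\mathfrak q}=0$. ∎

Restriction to $G_0$ removes the local conditions. Let $\mathcal B\subset\mathrm{Alt}(G_0)$ be the subgroup generated by the restrictions of all the groups $\frac1n\mathcal R_n$.

**Proposition 4.8.** *We have $\mathcal B=\mathrm{Alt}(G_0)$.*

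**Proof.** Let $\mathfrak p\in\mathcal P_n$, and let $N$ be the exact power of $\ell$ dividing $N\mathfrak p-1$. By Lemma 4.4 there is a character $\alpha:G\to\mathbb Z/N$ with $\alpha(\eta_{\mathfrak p})=1$ whose ramified primes outside $\ell$ and $\mathfrak p$ lie in $\mathcal P_{N^2}$. The same lemma gives $\alpha':G\to\mathbb Z/N$ which equals $v_{\mathfrak p}$ on $K_{\mathfrak p}^\times$ and vanishes at those other primes. We may also require that, outside $\ell$, it ramifies only at primes of $\mathcal P_N$ where $\alpha$ vanishes. Then $C_{\mathfrak p}:=\alpha\wedge\alpha'$ has invariant $1$ at $\mathfrak p$, and it vanishes on $K_{\mathfrak q}^\times$ for every other $\mathfrak q\nmid\ell$.

The character $\kappa_N:=N^{-1}\log\omega\bmod N$ of $H_N$ is unramified outside $\ell$ and trivial on $G_0$. Its value at $\pi_{\mathfrak q}$ is a unit for $\mathfrak q=\mathfrak p$, and is $0$ for $\mathfrak q\in\mathcal P_{N^2}$. So all the invariants of
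$$C_{\mathfrak p}-\kappa_N(\pi_{\mathfrak p})^{-1}\,\alpha\wedge\kappa_N\ \in\mathcal A_N$$
vanish. By Proposition 4.7, $\frac1NC_{\mathfrak p}$ restricts to an element of $\mathcal B$. So does its multiple $\frac1nC_{\mathfrak p}$.

The reduction of $C_{\mathfrak p}$ modulo $n$ gives an element of $\mathcal A_n$. For any $B\in\mathcal A_n$, Proposition 4.7 applies to $B-\sum_{\mathfrak p}(\mathrm{inv}_{\mathfrak p}B)\,C_{\mathfrak p}$, the sum being finite. Thus
$$\tfrac1nB|_{G_0}\in\mathcal B\qquad\text{for all }B\in\mathcal A_n.\tag{7}$$

We now prove by induction on $n$ that $\mathcal B$ contains the forms killed by $n$. Such a form factors through a finite abelian $\ell$-group. Decompose that group into cyclic factors. The form is then a sum of forms killed by $n/\ell$ and of forms $\frac1ne\wedge e'$ with $e,e':G_0\to\mathbb Z/n$. It suffices to treat the latter.

The pro-$\ell$ part of $G/G_0$ is $\mathbb Z_\ell$, so $e$ and $e'$ extend to $G$. If $\mathfrak q\nmid\ell$ is not in $\mathcal P_n$, then $e(\mathcal O_{\mathfrak q}^\times)\subset\ell\mathbb Z/n$. Apply Lemma 4.4, with modulus $n/\ell$ and $L=F_n$, to the primes of this kind where $e$ ramifies. It gives a character $\psi:G\to\ell\mathbb Z/n$ such that $e-\psi$ restricts to an element of $Y_n$. Choose $\psi'$ for $e'$ in the same way. The difference between $e\wedge e'$ and $(e-\psi)\wedge(e'-\psi')$ is killed by $n/\ell$. We conclude by (7) and the induction hypothesis. ∎

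We can now prove (ii). Let $\mathcal X\subset\mathrm{Alt}(G)$ be the subgroup generated by all the $\frac1nB_\xi$. For each $\gamma$, restriction to $G_0$ is injective on the forms which have $\gamma$ in their kernel. By (i) and Proposition 4.8, $\mathcal X$ contains all these forms.

Let $B\in\mathrm{Alt}(G)$, fix $\gamma$, and put $\kappa:=\log\omega/\log\omega(\gamma)$. Write $B(\gamma,\cdot)=\frac1ne$ with $e:G\to\mathbb Z/n$. Then $e(\gamma)=0$, and $B-\frac1n\kappa\wedge e$ has $\gamma$ in its kernel. Take $\mathfrak p\in\mathcal P_n$ at which $e$ is unramified. By Lemma 4.4, take $\alpha:G\to\mathbb Z/n$ with $\alpha(\eta_{\mathfrak p})=1$. After subtracting a multiple of $\kappa$, we may assume $\alpha(\gamma)=0$. We have
$$\kappa\wedge e=\alpha\wedge e+(\kappa-\alpha)\wedge e.$$
The first term has $\gamma$ in its kernel. The second has $\gamma\sigma_{\eta_{\mathfrak p}}$ in its kernel, and this element is another permitted choice of $\gamma$. Hence $B\in\mathcal X$. Lemma 1.1 completes the proof of Theorem 4.1. ∎

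## 5. Construction of examples

We first determine what units alone generate in exponent $\ell$.

**Proposition 5.1.** *Take $n=\ell$. The $\ell$-th roots of the Siegel monomials $x^\nu$, with $S$ ample, generate the maximal subextension of $K_\ell^{(2)}/K^{ab}$ of exponent $\ell$ which is unramified outside $\ell$. The whole extension $K^{(2)}_\ell/K^{ab}$ is ramified above every prime of $\mathcal P_\ell$, so it is not generated by roots of units.*

**Proof.** Let $\mathfrak q\nmid\ell$. By class field theory, a decomposition group of $\mathfrak q$ in $\mathcal G$ meets $\mathcal G'$ in its own commutator subgroup, which lies in the inertia group. So a character of $\mathrm{Gal}(K^{(2)}_\ell/K^{ab})$ is unramified above $\mathfrak q$ exactly when its form vanishes on $K_{\mathfrak q}^\times$. We showed above that every form on $G$ comes from such a character. The forms $C_{\mathfrak p}$ therefore give the last assertion.

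For $n=\ell$ the degree $d$ is prime to $\ell$. So $\mathcal A_\ell$ is identified with the group of all forms on $G$ killed by $\ell$. The number $x^\nu$ is $\ell$-central for $G$, because $x^{\nu(\gamma-a)}=x^{\gamma^d-a^d}$. By (1), its form is $da^{d-1}B_x$. By Theorem 3.1, this form vanishes on every $K_{\mathfrak q}^\times$ with $\mathfrak q\nmid\ell$. By Proposition 4.7, these forms generate all the forms killed by $\ell$ with that property. ∎

**Proposition 5.2.** *Let $M/K$ be an unramified extension whose group is the Heisenberg group over $\mathbb Z/n$. Then $MK^{ab}=K^{ab}(\sqrt[n]{\xi})$ for a single $\xi=\xi(n,S,\chi,\gamma)$.*

**Proof.** The commutator form of $M$ is $e\wedge e'$, for an unramified surjection $(e,e'):G\to(\mathbb Z/n)^2$. The cyclotomic $\mathbb Z_\ell$-extension of $K$ is totally ramified above $\ell$, so $(e,e')$ is already onto on $G_0$. We may therefore choose $\gamma$ in its kernel. Proposition 4.6 and Theorem 4.1(i) give a $\xi$ whose form is a unit multiple of $e\wedge e'$. ∎

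Finally we write out the analogue of Anderson's formula for two primes. Let $\mathfrak q_1=(\varepsilon_1)$ and $\mathfrak q_2=(\varepsilon_2)$ be distinct primes with $\varepsilon_i\equiv1\bmod n$. Suppose that each $\varepsilon_i$ is an $n$-th power modulo the other prime. Choose $\chi_i$ surjective on the units, with $\chi_i(\varepsilon_i)=0$. Then $z_i(\varepsilon_j)=0$ for $j\ne i$, and $z_i(\varepsilon_i)=-\chi_i1_{\mathcal O_{\mathfrak q_i}^\times}$. Definition 2.1 and Theorem 3.1 become
$$x=\prod_{\substack{y\in(\mathcal O/n\mathfrak q_1\mathfrak q_2)^\times\\ y\equiv1\bmod n}}g(y,n\mathfrak q_1\mathfrak q_2)^{\chi_1(y)\chi_2(y)},\qquad B_x=\pm\langle\lambda(\varepsilon_1),\lambda(\varepsilon_2)\rangle\;\chi_1\wedge\chi_2.$$

For instance, take $K=\mathbb Q(i)$, $n=3$, $\varepsilon_1=-11$ and $\varepsilon_2=-5+6i$. We have $-11\equiv29^3\bmod61$ and $-5+6i\equiv(2-2i)^3\bmod11$. The values $\lambda(\varepsilon_1)\equiv-1$ and $\lambda(\varepsilon_2)\equiv1-i$ are independent modulo $3$. The ray class field modulo $3$ is $F_3$, so every $S$ is ample. Let $\gamma\in G$ be any element which moves $\zeta_3$. Then $K^{ab}(\sqrt[3]{x^{\gamma-1}})$ has commutator form $\pm\chi_1\wedge\chi_2$. It therefore contains every Heisenberg extension of $K$ of degree $27$ built on the cyclic cubic extensions of conductors $(11)$ and $(-5+6i)$.
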